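\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent\textbf{Proof: }}{$\square$\medskip}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{Surface Subgroups Obstruct Universal Vassiliev Invariants in Every
Finite-Volume Hyperbolic 3-Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no oriented hyperbolic 3-manifold of finite volume has a
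universal Vassiliev invariant for links. Neither does any convex cocompact
one, apart from compression bodies and possibly twisted $I$-bundles, which
our theorem does not treat. The obstruction is an explicit combination of
chord diagrams built from a closed surface subgroup.
\end{abstract}

{\small \tableofcontents}

\section{Introduction}

Kontsevich's theorem says that every rational weight system comes from a
Vassiliev invariant of links in $\mathbb{R}^3$, or equivalently that there
is a universal Vassiliev invariant \cite{Kon}, \cite{BN}. Andersen, Mattes
and Reshetikhin extended the theorem to cylinders over punctured surfaces
and used it to quantize moduli spaces of flat connections \cite{AMR1},
\cite{AMR2}; see also \cite{Lie}, \cite{HM}. Andersen and Mattes \cite{AM}
then proposed a construction by configuration space integrals for cylinders
over closed surfaces. The definitions make sense in any oriented 3-manifold,
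where a universal invariant would play the role of perturbative
Chern--Simons theory around all flat connections at once. The basic question
is which 3-manifolds have one.

Vassiliev \cite{Vas} showed that there can be obstructions. The examples
that we know in the literature come from essential spheres and tori
\cite{Vas}, \cite{KiLi}, \cite{Kai}. In the absence of such surfaces the
evidence has pointed towards existence. A single step of integration is then
subject only to local conditions \cite{Lin}, \cite{Kal}, and the HOMFLY and
Kauffman weight systems integrate to all orders \cite{KL}, \cite{Kal2},
\cite{Kai}.

We show that existence nevertheless fails for \emph{every} hyperbolic
3-manifold of finite volume. It also fails for \emph{every} convex cocompact
hyperbolic 3-manifold which is not a compression body or a twisted
$I$-bundle. Definition \ref{integrable} and theorem \ref{MT} give the precise
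statement. For example, it fails for the cylinder over a closed surface of
genus at least two as soon as a 1-handle is attached on each side. We do not
decide the case of the cylinder itself, see remark \ref{cylinder}.

The idea is to make a surface of higher genus do the work of a torus. A
torus obstructs because a knot can be swept around it and return to its
starting position. No essential knot can do this on a surface of higher
genus. In section \ref{sliding} we construct a local combination of diagrams
which the 4T relation allows to slide freely along a trivalent graph,
dragging seven edges behind it. If the graph carries the 1-skeleton of a
surface, these edges can be swept across the 2-cell. Their crossings with a
fixed knot give a new relation. In section \ref{weight} we construct a weight
system which violates it. Section \ref{obstruction} supplies the surfaces,
using theorems of Kahn and Markovic, of Masters and Zhang, and of Cooper,
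Long and Reid.

We keep the notation $ch$ and $V$ of \cite{AM}. Several of our tools are
borrowed. Moving two-legged insertions through a diagram is a device of
Vogel \cite{Vog}, see also \cite{Les}. Summing crossings along a closed
homotopy is the method of \cite{Lin}, \cite{KL}, \cite{Vas}. Our weight
system combines Bar-Natan's thickening of diagrams to surfaces \cite{BN},
the double extension of Medina and Revoy \cite{MR}, and Lie algebras in
tensor categories \cite{Vog}, \cite{HV}.

\section{Diagrams and weight systems}

Let $M$ be a connected oriented 3-manifold, not necessarily compact. Links
are oriented and framed, and coefficients are rational.

\begin{definition}
A \emph{chord diagram} of degree $n$ in $M$ is a homotopy class of maps to
$M$ from a graph made of oriented circles, the \emph{cores}, and $n$ disjoint
chords ending on them. The span of these diagrams modulo 4T is $ch_n(M)$. A
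\emph{weight system} of degree $n$ is a linear form on $ch_n(M)$.
\end{definition}

A singular link $L$ with $n$ double points has a chord diagram $D_L$, whose
chords are mapped to the double points. Link invariants are extended to
singular links by the usual alternating sum over resolutions.

\begin{definition}\label{integrable}
A weight system $W$ of degree $n$ is \emph{integrable} if there is a link
invariant $f$ with $f(L)=W(D_L)$ whenever $L$ has $n$ double points. A
\emph{universal Vassiliev invariant} is a link invariant $V$ with values in
$\prod_n ch_n(M)$ such that $V(L)=D_L+(\text{terms of higher degree})$ for
all singular links $L$.
\end{definition}

If $V$ exists, then $W\circ V$ integrates $W$. Allowing real or complex
values changes nothing, since we may compose with a $\Q$-linear projection
to $\Q$.

A chord is \emph{isolated} if it forms a null-homotopic loop with an arc of a
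core containing no other endpoints. The weight systems for unframed links
are those which vanish on diagrams with an isolated chord. Our weight
systems will have this property. Since an invariant of unframed links is
also an invariant of framed links, our results cover both theories.

\begin{definition}
A \emph{Feynman diagram} in $M$ is a homotopy class of maps to $M$ from a
trivalent graph with a set of disjoint oriented cores. The edges outside the
cores are called \emph{dashed}. Each vertex outside the cores carries a cyclic
orientation, and each component of the dashed graph must meet a core. The
degree is half the number of vertices.
\end{definition}

Unlike \cite{AM}, we allow the dashed graph to be essential in $M$. A diagram
in $M$ is the same thing as an abstract diagram with a flat
$\pi_1(M)$-bundle. We use the following version of \cite[theorem 6]{BN},
which is proved for diagrams labelled by an arbitrary group in
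\cite[section 4]{HM}.

\begin{lemma}
The space $ch_n(M)$ is naturally isomorphic to the span of the Feynman
diagrams of degree $n$ in $M$ modulo STU. The relations AS and IHX hold in it.
\end{lemma}

The next lemma is the only place where links enter the argument.

\begin{lemma}\label{crossing}
Let $W$ be an integrable weight system of degree $n\ge1$ which vanishes on
disconnected diagrams, and let $\gamma$ be a knot in $M$. There is a weight
system $W_\gamma$ of degree $n-1$ on $M\setminus\gamma$ with the following
property. Suppose that $D_+$ and $D_-$ differ by passing through $\gamma$ a
dashed edge $e$ which starts on a core. Then
\[
W_\gamma(D_+)-W_\gamma(D_-)=W(D_\times),
\]
where $D_\times$ has $\gamma$ as an extra core, joined to $e$ by a new edge at
the crossing point. The sign of the crossing and the orientation of the new
vertex are determined by a fixed rule from the direction of $e$.
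\end{lemma}

\begin{proof}
Let $f$ integrate $W$. The invariant $L\mapsto f(L\cup\gamma)$ of links in
$M\setminus\gamma$ vanishes when $L$ has $n$ double points, because
$D_{L\cup\gamma}$ is disconnected. When $L$ has $n-1$ double points, its value
is therefore unchanged by crossing changes of $L$. In particular it is
unchanged by adding two twists to the framing of a component.

Average $f$ over all ways of adding zero or one twist to each component. The
average still integrates $W$, and now the value just considered does not
depend on the framing of $L$. Thus it depends only on the chord diagram of $L$
in $M\setminus\gamma$. It satisfies 4T for the usual reason, and so defines
$W_\gamma$.

When an arc of a core passes through $\gamma$, the value of $W_\gamma$ jumps
by the value of $W$ on the diagram with a chord from that arc to $\gamma$.
This holds for chord diagrams by definition, and for Feynman diagrams by
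STU. To pass $e$ through $\gamma$, first drag its starting point along $e$
beyond the place of the crossing, pulling a thin finger of the core with it.
The two sides of the finger then cross $\gamma$ with opposite signs. By STU
the two resulting terms add up to $D_\times$.
\end{proof}

\section{Sliding}\label{sliding}

\subsection{Coupons}

A \emph{coupon} is a linear combination of pieces of Feynman diagrams, with
closed cores and with an ordered set of free dashed ends called \emph{legs}.
We always map a coupon to a single point of $M$. An identity between coupons
modulo STU, AS and IHX then remains true inside any diagram in $M$.

We write coupons as multilinear forms, with one variable for each leg. An
edge is $\langle u,v\rangle$, and a trivalent vertex is
$\langle[u,v],w\rangle$. If a variable is repeated, we average over the
permutations of the corresponding legs. By STU and IHX, every coupon $T$ is
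\emph{invariant} \cite[lemma 3.1]{BN}:
\[
\sum_i T(u_1,\dots,[w,u_i],\dots,u_k)=0 .
\]

Let $p_k$ be a single core with $k$ legs, averaged over all orders of the
legs. Write $z$ for $p_1$ when it is used to cap off a leg of another
coupon. We define four symmetric coupons with two legs:
\begin{align*}
\beta_0(u,v)&=\langle u,v\rangle, & \beta_1(u,v)&=p_2(u,v),\\
\beta_2(u,v)&=p_3(z,u,v), & \beta_3(u,v)&=p_4(z,z,u,v).
\end{align*}
We regard them as operators which can be inserted in an edge. Invariance and
AS give
\begin{equation}\label{centroid}
\beta_i[u,v]=[\beta_iu,v]=[u,\beta_iv].
\end{equation}
So $\beta_i$ passes freely through a dashed vertex. It follows that
\begin{equation}\label{swap}
[\beta_iu,\beta_jv]=\beta_i[u,\beta_jv]=\beta_i[\beta_ju,v]=[\beta_ju,\beta_iv].
\end{equation}

\begin{definition}
With the sum taken over the permutations $s$ of $\{0,1,2,3\}$, set
\begin{multline*}
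\tau(x_1,x_2,x_3;y_0,y_1,y_2,y_3)\\
=\sum_s\sgn(s)\,p_7(x_1,x_2,x_3,\beta_{s(0)}y_0,\beta_{s(1)}y_1,
\beta_{s(2)}y_2,\beta_{s(3)}y_3).
\end{multline*}
\end{definition}

This coupon is symmetric in its first three legs. It is alternating in the
last four, which we call the \emph{marked} legs.

\begin{lemma}\label{kill}
Suppose that in a diagram containing $\tau$ two marked legs are joined,
outside $\tau$, by a dashed path through at least one trivalent vertex. Then
the diagram is zero.
\end{lemma}

\begin{proof}
In each term of the sum, use (\ref{centroid}) to move the two operators on
these legs along the path until they sit next to the same vertex. Exchange
them by (\ref{swap}) and move them back. Hence terms which differ by this
transposition are equal, and they occur with opposite signs.
\end{proof}

\begin{lemma}\label{horizontal}
We have
\[
\sum_{k=1}^4\tau(x_1,\dots,\widehat{x_k},\dots,x_4;\,[w,x_k],y_1,y_2,y_3)=0,
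\]
and likewise with the bracket in any other marked leg.
\end{lemma}

\begin{proof}
Apply the invariance of $p_7$ under $\beta_{s(0)}w$ to the arguments
\[
x_1,\ x_2,\ x_3,\ x_4,\ \beta_{s(1)}y_1,\ \beta_{s(2)}y_2,\ \beta_{s(3)}y_3,
\]
and take the alternating sum over $s$. By (\ref{centroid}), the brackets with
the $x_k$ give the stated sum. By (\ref{swap}), a term containing
$[\beta_{s(0)}w,\beta_{s(i)}y_i]$ is symmetric in $s(0)$ and $s(i)$, so these
terms cancel. The last assertion holds because $\tau$ is alternating in the
marked legs.
\end{proof}

\subsection{The sliding coupon}

\begin{definition}
Set
\[
\sigma(u,v)=\tau\bigl(u,x,x;\;v,\,[x',u_1],\,[x',u_2],\,y\bigr).
\]
The seven legs $x,x,x',x',u_1,u_2,y$ are the \emph{tails} of $\sigma$.
\end{definition}

\begin{proposition}\label{pass}
The identity
\[
\sigma([u,w],v)=\sigma(u,[w,v])
\]
holds in every diagram in which the legs $u$, $v$, $w$ are joined to each
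other by dashed paths outside the displayed coupon.
\end{proposition}

\begin{proof}
We use the invariance of $\tau$ under $w$. In the three terms where $w$ acts
on one of the last three arguments, that marked leg is joined to the marked
leg $v$. These terms vanish by lemma \ref{kill}. What remains is
\[
\sigma([u,w],v)-\sigma(u,[w,v])
=2\,\tau\bigl(u,[w,x],x;\;v,[x',u_1],[x',u_2],y\bigr).
\]
It therefore suffices to show that
\[
R(x_1,x_2,x_3)=\tau\bigl(u,[w,x_0],x_1;\;v,[x_2,u_1],[x_3,u_2],y\bigr)
\]
is antisymmetric in $x_2$ and $x_3$.

Apply lemma \ref{horizontal} to the four arguments $u$, $[w,x_0]$, $x_1$,
$x_2$, and to the bracket with $u_1$ in the second marked leg. When $u$ or
$[w,x_0]$ is the argument inside this bracket, the second marked leg is joined
to $v$, and the term vanishes by lemma \ref{kill}. The other two terms say
that $R$ is antisymmetric in $x_1$ and $x_2$. In the same way, the bracket
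with $u_2$ shows that $R$ is antisymmetric in $x_1$ and $x_3$. These two
transpositions generate the symmetric group, so $R$ is alternating.
\end{proof}

\subsection{Sliding along a graph}\label{graph}

Fix $g\ge2$, and let $\Gamma$ be the 1-skeleton of a prism over a polygon with
$2g-1$ sides. This graph is trivalent, planar and 3-connected. It has $4g-2$
vertices and first Betti number $2g$. Orient its vertices, and choose a base
point in the middle of an edge.

Suppose we are given a based map from $\Gamma$ to a 3-manifold, and based
loops $h_1,\dots,h_4$ in that manifold.

\begin{definition}
For a based loop $k$, the element $D(k)$ is formed as follows. Take $\Gamma$ as
a dashed graph, and insert $\sigma$ at the base point by its legs $u,v$. Let all
seven tails run along $k$. End the tails $x,x,x',x',u_1,u_2,y$ on seven new
cores, which run along $h_1,h_1,h_2,h_2,h_3,h_4,h_3$ respectively.
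\end{definition}

\begin{proposition}\label{slide}
If $k$ lies in the image of $\pi_1(\Gamma)$, then $D(k)=D(1)$.
\end{proposition}

\begin{proof}
Moving $\sigma$ along an edge, with the tails trailing behind, is a homotopy.
The complement of a vertex of $\Gamma$ is connected. So proposition \ref{pass}
lets us move $\sigma$ through any vertex, from any of its three edges to any
other. Three such moves around one vertex return $\sigma$ to its edge with its
direction reversed, so the direction does not matter. Hence we can carry
$\sigma$ around any loop in $\Gamma$.
\end{proof}

The diagrams in $D(k)$ are connected and have $14$ cores, of which $7$ lie in
$\sigma$. If we collapse each core to a point, we get $\Gamma$ with some trees
attached. In general, collapsing the $c$ cores of a connected diagram of
degree $n$ gives a graph with first Betti number
\begin{equation}\label{betti}
n+1-c .
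\end{equation}
So $D(k)$ has degree $2g+13$.

\section{The weight system}\label{weight}

Let $\Sigma$ be a closed oriented surface of genus $g$, and let
$\Delta\subset\Sigma$ be a disc with the base point on its boundary. Put
$H=\pi_1(\Sigma)$ and $A=H_1(\Sigma;\Z)$. We work with the group
\[
K=H*\langle h_0\rangle*\dots*\langle h_4\rangle,
\]
where the $h_i$ have infinite order. Let $\ell:K\to A$ be the abelianization
on $H$ and zero on the $h_i$.

Fix a based homotopy equivalence
$\Gamma\to\Sigma\setminus\operatorname{int}\Delta$. It identifies
$H_1(\Gamma;\Z)$ with $A$. Let $\delta\in H$ be the image of the boundary of one
face of the prism. Then $\ell(\delta)$ belongs to a basis of $A$, so we can fix
$\alpha:A\to\Z$ with $\alpha(\ell(\delta))=1$. In particular $\delta$ is not a
proper power, and so it generates its centralizer in $H$.

\subsection{A nilpotent Lie algebra}

Let $U=\Q^4$, with basis $e_1,\dots,e_4$. We make
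\[
\fn=U\oplus\ext^2U\oplus(U\otimes A)
\]
into a Lie algebra by setting $[y,y']=y\wedge y'$ for $y,y'\in U$ and declaring
the other two summands central. An element $k\in H$ acts on $\fn$ by
$y\mapsto y+y\otimes\ell(k)$ on $U$ and by the identity on the centre.

Let $E=U\oplus(U\otimes A)$ be the abelianization of $\fn$, and let
$G=E\rtimes H$. We let $E$ act on $\fn$ by $\exp\ad$. The product in $G$ and its
action on $\fn$ are then
\begin{align*}
(a,c,k)(a',c',k')&=(a+a',\;c+c'+a'\otimes\ell(k),\;kk'),\\
(a,c,k)\cdot(y,\omega,d)&=(y,\;\omega+a\wedge y,\;d+y\otimes\ell(k)).
\end{align*}
Both $G$ and the abelian Lie algebra $E$ act on the finite-dimensional space
\[
N=\bigl(S^2\fn\otimes\ext^3\fn\bigr)\big/
\operatorname{span}\{x^2\otimes[x,u]\wedge y\wedge y'\;:\;x,u,y,y'\in\fn\}.
\]
We now construct some linear forms on $N$.

Identify $\ext^3U$ with $U^*$, and $\ext^3U^*$ with $U$. For $x\in U$ and
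$\omega_i\in\ext^2U$, the three covectors $x\wedge\omega_i$ annihilate $x$. Their
exterior product in $\ext^3U^*$ is therefore a multiple of $x$, which we write as
\[
F(x;\omega_1,\omega_2,\omega_3)\,x .
\]
The product is cubic in $x$, so $F$ is a quadratic polynomial in $x$. It is
trilinear and alternating in the $\omega_i$, and it vanishes if
$\omega_1\in x\wedge U$. Moreover
\begin{equation}\label{value}
F(e_1;\,e_2\wedge e_3,\,e_2\wedge e_4,\,e_4\wedge e_3)=\pm1 .
\end{equation}

Let $\Pi$ be a group with a distinguished element $\xi$. We call a homomorphism
$\rho:\Pi\to G$ \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item The $H$-component of $\rho$, followed by $\ell$, induces an isomorphism
$H_1(\Pi;\Z)\to A$.
\item $\rho(\xi)=(a_0,c_0,\delta)$ for some $a_0$ and $c_0$.
\end{enumerate}
In this case there is a unique homomorphism $\phi:A\to U$ such that
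$a=\phi(\ell(k))$ for all $(a,c,k)$ in the image of $\rho$. Put
$\nu=(1\otimes\alpha)c_0\in U$, and define a linear map $q_\rho:\fn\to\ext^2U$ by
\[
q_\rho(y,\omega,y'\otimes\lambda)=\omega+y'\wedge\phi(\lambda)+\nu\wedge y .
\]
Write $x_U$ for the $U$-component of $x\in\fn$. Since
$q_\rho[x,u]=x_U\wedge u_U$, the formula
\[
\eta_\rho(x^2\otimes y_1\wedge y_2\wedge y_3)=F(x_U;q_\rho y_1,q_\rho y_2,q_\rho y_3)
\]
defines a linear form on $N$.

\begin{lemma}\label{eta}
Let $\rho$ be admissible, $m\in N$ and $t=(a,c,k)\in G$.
\begin{enumerate}
\item If $t$ lies in the image of $\rho$, then $\eta_\rho(tm)=\eta_\rho(m)$.
\item If $k$ commutes with $\delta$, then $\eta_{t\rho t^{-1}}(tm)=\eta_\rho(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $G$ preserves $x_U$, so it is enough to prove the corresponding
statements for $q_\rho$. For every $t$ we have
\[
q_\rho(tx)-q_\rho(x)=\bigl(a-\phi(\ell(k))\bigr)\wedge x_U .
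\]
This gives the first statement. For the second, write $k=\delta^i$. The right
side is then $(a-ia_0)\wedge x_U$. Conjugation by $t$ preserves $\phi$ and adds
$(ia_0-a)\otimes\ell(\delta)$ to $c_0$. So it adds $ia_0-a$ to $\nu$, and the two
changes cancel.
\end{proof}

\subsection{A Frobenius algebra}

Let $\mathcal C$ be the $\Q$-linear symmetric monoidal category with the
following presentation. It is generated by a symmetric Frobenius algebra
$B$, whose trace we call $\tr$, together with morphisms
\[
k:B\to B\ \ (k\in H),\qquad \partial_e:B\to B\ \ (e\in E),\qquad
m:\mathbf 1\to B\ \ (m\in N).
\]
The last two depend linearly on $e$ and $m$. The further relations are these.
\begin{itemize}
\item[(R1)] $H$ acts by automorphisms of the Frobenius algebra.
\item[(R2)] The $\partial_e$ are commuting derivations, with
$\tr\circ\,\partial_e=0$ and $k\partial_ek^{-1}=\partial_{ke}$.
\item[(R3)] Each $m$ is central, with $k\circ m=km$ and $\partial_e\circ m=e\cdot m$.
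\item[(R4)] The product in $B$ of any two elements of $N$ is zero.
\end{itemize}
We adjoin finite direct sums, so that finite-dimensional vector spaces are
objects of $\mathcal C$. Calculations with elements below are shorthand for
their multilinear versions, which make sense in $\mathcal C$.

The space $\operatorname{End}(\mathbf 1)$ is spanned by closed string
diagrams. Such a diagram thickens to a compact oriented surface with
boundary. Replace its occurrences $\partial_{e^{(1)}},\dots,\partial_{e^{(r)}}$ of
derivations by the elements $t_1e^{(1)},\dots,t_re^{(r)}$ of $G$, where the $t_i$
are scalar parameters. The group elements on the strings now define a flat
$G$-bundle on the surface. Each occurrence of an element of $N$ gives a vector
in a fibre of the associated bundle with fibre $N$.

\begin{definition}
Set $\chi=0$ on a closed string diagram unless its surface is connected of
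genus zero, it contains exactly one element $m$ of $N$, and $\ell$ applied to the
holonomy identifies its first homology with $A$.

In that case consider a boundary circle whose holonomy in $H$ is conjugate to
$\delta$. Choose a base point on it, and let $\xi$ be the boundary loop. Trivialize
the fibre there so that the holonomy $\rho$ is admissible. Transport $m$ to the
base point and apply $\eta_\rho$. The sum over all such boundary circles is a
polynomial in the $t_i$, and $\chi$ is its coefficient of $t_1\cdots t_r$.
\end{definition}

\begin{lemma}
This defines a linear form $\chi:\operatorname{End}(\mathbf 1)\to\Q$.
\end{lemma}

\begin{proof}
By lemma \ref{eta} the result depends neither on the path along which $m$ is
transported nor on the trivialization. Parallel transport along the boundary
shows that it does not depend on the base point. So the polynomial depends
only on the oriented surface, the flat bundle, and the vector $m$ up to
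parallel transport.

The Frobenius relations and the centrality of $m$ do not change these data.
Neither does multiplying adjacent elements of $G$, nor a gauge transformation
at a vertex. Taking the group elements in $H$ gives (R1) and $k\circ m=km$.
Taking some of them to be $te$ and differentiating at $t=0$ gives (R2) and
$\partial_e\circ m=e\cdot m$. The result is linear in $m$ and in each $e^{(i)}$.
Finally, (R4) is respected because $\chi$ vanishes on diagrams with two
elements of $N$.
\end{proof}

\subsection{A metric Lie algebra}

Let $\hat\fn=\fn\otimes\Q[s_1,s_2,s_3]/(s_1,s_2,s_3)^2$. For
$X=x+s_1y_1+s_2y_2+s_3y_3\in\hat\fn$, let $\bar X$ be the image of $x$ in $E$, and put
\[
\Phi(X)=x^2\otimes y_1\wedge y_2\wedge y_3\in N .
\]
We let $\hat\fn$ act on $N$ through $E$. Then $\Phi$ is $\hat\fn$-equivariant. This is
clear for $\fn$. An element $s_iu$ moves $y_i$ in the direction $[u,x]$, and the
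corresponding derivative of $\Phi$ is zero by the definition of $N$. Equivariance
under $X$ itself gives
\begin{equation}\label{XPhi}
\bar X\cdot\Phi(X)=0 .
\end{equation}

Let $\fa$ be the kernel of the map $N\otimes E\to N$, $m\otimes e\mapsto e\cdot m$. It
is a module over $\hat\fn$, which acts on the first factor. Regard it as an abelian
Lie algebra and form
\[
\fd=\hat\fn\ltimes\fa .
\]
We let $X\in\hat\fn$ act on $B$ by $\partial_{\bar X}$, and $\sum m\otimes e\in\fa$ by
$\sum m\,\partial_e$. These operators are derivations because $m$ is central. They
annihilate the trace, because
\[
\sum\tr(m\,\partial_eb)=-\sum\tr((e\cdot m)b)=0 .
\]
We have $[\partial_e,m\partial_{e'}]=(e\cdot m)\partial_{e'}$ by (R3), and
$[m\partial_e,m'\partial_{e'}]=0$ by (R4). So this is an action of $\fd$.

Now form the double extension \cite{MR} of the commutator Lie algebra of $B$ by
$\fd$, and add an orthogonal central line:
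\[
\fg=\fd\oplus B\oplus\fd^*\oplus\Q .
\]
Its metric is the sum of the natural pairing on $\fd\oplus\fd^*$, the form
$\tr(bb')$, and the standard form on $\Q$. The subalgebra $\fd$ acts on $B$ as above
and on $\fd^*$ by the coadjoint action. The summand $\fd^*$ commutes with
$B\oplus\fd^*$, and
\[
[b,b']=(bb'-b'b)+\bigl(X\mapsto\tr((Xb)b')\bigr)\in B\oplus\fd^* .
\]
Thus $\fg$ is a metric Lie algebra in $\mathcal C$, and $H$ acts on it by isometric
automorphisms.

Extend $\Phi(X)$ and $\bar X$ to $X\in\fd$ by projecting to $\hat\fn$. By (\ref{XPhi}),
the element $\Psi(X)=\Phi(X)\otimes\bar X$ lies in $\fa$. Extend multiplication by
$s_i$ from $\hat\fn$ to $\fd$ by zero on $\fa$. We write a general element of $\fg$ as
$(X,b,\lambda,\zeta)$.

\begin{proposition}
The polynomials
\[
Q_i=\lambda(s_iX)\quad(i=1,2,3),\qquad
P=\tfrac12\tr\bigl(\Phi(X)b^2\bigr)+\lambda(\Psi(X)),
\]
of degrees $2$ and $7$, are invariant under $\fg$ and under $H$.
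\end{proposition}

\begin{proof}
The maps $s_i:\fd\to\fd$, $\Psi:\fd\to\fd$ and $\Phi:\fd\to B$ are equivariant under $H$
and $\hat\fn$. They are also equivariant under $\fa$. Indeed, they factor through
$\fd/\fa$, while $\fa$ commutes with $s_i\hat\fn$ and with $\fa$, and annihilates $N$ by
(R4). This proves invariance under $H$ and $\fd$.

An element $\lambda'\in\fd^*$ changes $Q_i$ by $\lambda'([X,s_iX])$ and $P$ by
$\lambda'([X,\Psi(X)])$. Both vanish by equivariance.

An element $b'\in B$ fixes $X$, changes $b$ by $b'b-bb'-Xb'$, and changes $\lambda(Y)$
by $\tr((Yb')b)$. So it fixes $Q_i$, since $s_iX$ acts trivially on $B$. The change
in $P$ is
\[
\tr\bigl(\Phi(X)\,b\,(b'b-bb')\bigr)-\tr\bigl(\Phi(X)\,b\,(Xb')\bigr)
+\tr\bigl(\Phi(X)(\partial_{\bar X}b')\,b\bigr).
\]
The first term vanishes because $\Phi(X)$ is central and the trace is cyclic. By
(R4) we have $\Phi(X)(Xb')=\Phi(X)\partial_{\bar X}b'$, so the other two cancel.
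\end{proof}

\subsection{Evaluating diagrams}

An invariant polynomial on $\fg$ is an invariant linear form on its symmetric
algebra. The Poincar\'e--Birkhoff--Witt symmetrization turns it into a
\emph{trace}, that is, a sequence of cyclically invariant morphisms
$\fg^{\otimes k}\to\mathbf 1$ satisfying STU. This construction is given by universal
multilinear formulas, so it is valid in $\mathcal C$ \cite{DM}, \cite{HV}. Let $T$ be
the trace obtained from
\[
\zeta+Q_1+\zeta Q_2+\zeta^2Q_3+P,
\]
whose terms have degrees $1,2,3,4,7$. Let $T'$ be the trace obtained from the
metric, so that $T'(uv)=\langle u,v\rangle$.

Put $e_0=e_4$, and view the $e_i$ as elements of $\fn\subset\fd\subset\fg$. Let $\epsilon$ be
a formal variable. We extend the action of $H$ on $\fg$ to $K$ by letting $h_i$ act as
$\exp(\epsilon\ad e_i)$.

Consider a Feynman diagram with a flat $K$-bundle. We evaluate its dashed part
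in the usual way, by the bracket, the metric and the holonomy. A core is
treated according to its holonomy, as follows.
\begin{itemize}
\item If the holonomy is trivial, trivialize the bundle along the core and apply
$T$ to the legs. The trivialization does not matter, since $T$ is $K$-invariant.
\item If it is conjugate to $h_i$, cut the core at a point and trivialize so that
the gluing at the cut is $h_i$. Apply $T'(\exp(\epsilon e_i)u_1\cdots u_k)$ to the legs,
multiplying in the order in which holonomies are composed. Cyclicity of $T'$
shows that we can move the cut past a leg. It also shows that we can change the
trivialization by $h_i$, which generates its centralizer.
\item In all other cases the diagram has value zero.
\end{itemize}
The result lies in $\operatorname{End}(\mathbf 1)[[\epsilon]]$ and respects STU. Let $W'$ be
the number obtained by applying $\chi$ to the coefficient of $\epsilon^8$. It is a
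weight system on any 3-manifold with fundamental group $K$.

For $k\in K$, let $D^\times(k)$ be the sum of the seven elements obtained from $D(1)$
as follows: add a core along $h_0$, and join it by an edge with holonomy $k$ to one
of the seven tails. The seven new vertices are oriented alike. This element has
$15$ cores and degree $2g+14$.

\begin{proposition}\label{evaluate}
\begin{enumerate}
\item $W'$ vanishes on connected diagrams of degree $2g+14$ with $15$ cores which
have an isolated chord.
\item $W'(D^\times(k))$ is nonzero and independent of $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be connected, of degree $2g+14$ and with $15$ cores, each of them trivial or
conjugate to some $h_i$. Let $\bar D$ be the graph obtained by collapsing the cores.
By (\ref{betti}) it has first Betti number $2g$, and $\ell$ induces a map
$H_1(\bar D)\to A$.

Expand the value of $D$ into closed string diagrams. Each string diagram maps to
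$\bar D$, compatibly with $\ell$. For $\chi$ to be nonzero on it, its first homology must
map onto $A\cong\Z^{2g}$. This is impossible if $D$ has an isolated chord, since that
chord gives a nonzero class in the kernel of $H_1(\bar D)\to A$. The first statement
follows.

For $D^\times(k)$, the same reasoning shows that only those terms contribute in which
all edges of $\Gamma$ carry the summand $B$ of $\fg$. This includes the two half-edges at
$\sigma$. So we need $\sigma(u,v)$ only for $u,v\in B$.

A core $h_i$ with one leg gives $T'(\exp(\epsilon e_i)u)=\epsilon\langle e_i,u\rangle$, so it
feeds the vector $\epsilon e_i\in\fn$ into that leg. For $i=1,2,3$, the coupon $\beta_i$ acts
as a nonzero multiple of $s_i$ on $\fd$ and as zero on $B$. Hence only permutations with
$s(0)=0$ contribute to $\sigma(u,v)$. No argument of $p_7$ lies in $\fd^*$, so only the first
term of $P$ contributes. Since $\Phi$ is alternating in $y_1,y_2,y_3$, the six remaining
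permutations contribute equally. For tails in $\fn$ we obtain, up to a nonzero constant,
\[
\sigma(u,v)=\tr(m\,uv),\qquad m=x^2\otimes[x',u_1]\wedge[x',u_2]\wedge y .
\]
In $D(1)$, omitting the factors $\epsilon$, this element is
\[
m_0=e_1^2\otimes(e_2\wedge e_3)\wedge(e_2\wedge e_4)\wedge e_3 .
\]

The new core feeds in a $K$-translate of $\epsilon e_4$. Up to the factor $\epsilon$, this vector
differs from $e_4$ by a central element of $\fn$. Summing over the seven tails therefore
replaces $m_0$ by $\pm m_1$, independently of $k$, where
\begin{align*}
m_1=e_4\cdot m_0={}&e_1^2\otimes(e_2\wedge e_3)\wedge(e_2\wedge e_4)\wedge(e_4\wedge e_3)\\
&+2\,e_1(e_4\wedge e_1)\otimes(e_2\wedge e_3)\wedge(e_2\wedge e_4)\wedge e_3 .
\end{align*}

It remains to evaluate $\Gamma$ in $B$ with $m_1$ inserted. Each vertex gives
$\tr(bb'b'')-\tr(b'bb'')$, so we get the signed sum of all oriented thickenings of
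$\Gamma$. Only those of genus zero count. Since $\Gamma$ is 3-connected, Whitney's theorem
says that there are exactly two, which are mirror images. They have the same sign,
because the number of vertices is even.

No derivations occur in these two string diagrams, so we can take $\rho$ with values in
$H$. Then $\phi=0$ and $\nu=0$, and $q_\rho$ is the $H$-invariant projection onto $\ext^2U$.
The second term of $m_1$ is killed by $\eta_\rho$, and (\ref{value}) gives
$\eta_\rho(m_1)=\pm1$. Every boundary circle conjugate to $\delta$ contributes this same
number. There is at least one such circle, by the choice of $\delta$.
\end{proof}

\section{The obstruction}\label{obstruction}

\subsection{Sweeping across a surface}

\begin{theorem}\label{criterion}
Let $j:\Sigma\to M$ be injective on fundamental groups, where $\Sigma$ is closed and
oriented of genus $g\ge2$. Suppose that $h_0,\dots,h_4\in\pi_1(M)$ satisfy the following
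conditions.
\begin{enumerate}
\item Together with $H=j_*\pi_1(\Sigma)$ they generate the free product $K$ of $H$ and five
infinite cyclic groups.
\item They are pairwise non-conjugate in $\pi_1(M)$, and each generates its centralizer
in $\pi_1(M)$.
\item In the covering $M_K$ with group $K$, the lift of $\Sigma$ has nonzero intersection
number with $h_0$.
\end{enumerate}
Then $M$ has a weight system of degree $2g+14$ which vanishes on diagrams with an isolated
chord and is not integrable.
\end{theorem}

\begin{proof}
A loop in $M$ of class $h_i$ has exactly one lift to $M_K$ which is closed and conjugate in
$K$ to one of $h_0,\dots,h_4$. Indeed, suppose that $th_it^{-1}=kh_{i'}k^{-1}$ with
$t\in\pi_1(M)$ and $k\in K$. The second condition gives $i=i'$ and
$k^{-1}t\in\langle h_i\rangle$, so $t\in K$. We call this lift the \emph{preferred} one.

Let $D$ be a connected diagram in $M$ of degree $2g+14$ with $15$ cores, not all of them
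null-homotopic. Set
\[
W(D)=\sum_{\tilde D}W'(\tilde D),
\]
summed over the lifts of $D$ to $M_K$. A nonzero term must use the preferred lift of each
essential core, so there is at most one. Set $W=0$ on all other diagrams. The three
diagrams of an STU relation collapse to the same graph, so their lifts correspond to each
other. Hence $W$ is a weight system. By proposition \ref{evaluate} it vanishes on diagrams
with an isolated chord.

Suppose that $W$ is integrable. Choose a knot $\gamma$ of class $h_0$ which is transverse to
$j$ and misses based loops representing $h_1,\dots,h_4$. After an isotopy of $\Sigma$, the
finite set $j^{-1}(\gamma)$ lies in the interior of $\Delta$. Then $\Gamma$ is mapped into
$M\setminus\gamma$, and the loop $j(\partial\Delta)$ lies in the image of $\pi_1(\Gamma)$ in
$\pi_1(M\setminus\gamma)$. By proposition \ref{slide},
\[
D(j(\partial\Delta))=D(1)\qquad\text{in }ch_{2g+13}(M\setminus\gamma).
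\]

Now shrink $\partial\Delta$ to the base point across $\Delta$, carrying the tails along. At each
point $p\in j^{-1}(\gamma)$ all seven tails pass through $\gamma$. Lemma \ref{crossing} gives
\begin{equation}\label{relation}
0=W_\gamma\bigl(D(j(\partial\Delta))\bigr)-W_\gamma\bigl(D(1)\bigr)
=\pm\sum_{p\in j^{-1}(\gamma)}\operatorname{sign}(p)\,W(D_p).
\end{equation}
Here $D_p$ is the sum of the seven ways of joining $\gamma$ to a tail of $D(1)$, by an edge
which runs in $\Delta$ from $p$ to the base point.

The only lift of $D(1)$ that can contribute is the one at the base point of $M_K$, since it
uses the preferred lifts of its cores. Let $\tilde\jmath$ be the based lift of $j$, and let
$\tilde\gamma$ be the preferred lift of $\gamma$. If $\tilde\jmath(p)\notin\tilde\gamma$, then
$W(D_p)=0$. If $\tilde\jmath(p)\in\tilde\gamma$, then $D_p$ lifts to some $D^\times(k)$. By
proposition \ref{evaluate}, the sum in (\ref{relation}) is thus a nonzero multiple of the
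intersection number of $\tilde\jmath(\Sigma)$ and $\tilde\gamma$. This contradicts the third
condition.
\end{proof}

\subsection{Surface subgroups of Kleinian groups}

Let $\pi\subset PSL_2(\mathbb C)$ be discrete and torsion free, with limit set $\Lambda(\pi)$. By
a \emph{quasi-Fuchsian} subgroup we mean a convex cocompact subgroup $H$ isomorphic to the
fundamental group of a closed oriented surface of genus at least two. Its limit set is a
Jordan curve, and $H$ acts freely and properly discontinuously on the two complementary
discs $\Omega_+$ and $\Omega_-$. We refer to \cite{Mas} for standard facts on Kleinian groups.

\begin{lemma}\label{primitive}
Suppose that $\pi$ is non-elementary. Let $O^+$ and $O^-$ be disjoint closed discs whose
interiors meet $\Lambda(\pi)$. There are loxodromic elements $h\in\pi$ of arbitrarily large
translation length which generate their centralizers and map the complement of $O^-$ into
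$O^+$.
\end{lemma}

\begin{proof}
Choose a loxodromic $a\in\pi$ whose attracting and repelling fixed points lie in the
interiors of $O^+$ and $O^-$. Choose $b\in\pi$ which does not commute with $a$. As $\pi$ is
discrete and torsion free, $b$ sends no fixed point of $a$ to a fixed point of $a$. So for
large $r$ the element $h=a^rba^r$ maps the complement of $O^-$ into $O^+$.

Conjugate so that $a=\operatorname{diag}(\mu,\mu^{-1})$ with $|\mu|>1$. All entries of $b$ are
then nonzero. Hence $h$ has translation length $4r\log|\mu|+O(1)$, and its fixed points have
absolute values comparable to $|\mu|^{2r}$ and $|\mu|^{-2r}$.

Choose $\varepsilon>0$ so that distinct $\pi$-translates of the oriented axis of $a$ are more than
$2\varepsilon$ apart in the unit tangent bundle. The axis of $h$ is $\varepsilon$-close to that of
$a$ along a segment of length $4r\log|\mu|-O(1)$. For large $r$ this exceeds half the
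translation length of $h$. If $h$ were a proper power, the translates of the segment under a
root of $h$ would cover the axis of $h$. By connectedness this whole axis would be
$\varepsilon$-close to the axis of $a$. That is impossible, since their endpoints differ. So $h$ is
not a proper power, and it generates its centralizer, which is infinite cyclic.
\end{proof}

\begin{proposition}\label{pingpong}
Let $H\subset\pi$ be quasi-Fuchsian, and suppose that $\Lambda(\pi)$ meets both $\Omega_+$ and
$\Omega_-$. Then $H$ satisfies the hypotheses of theorem \ref{criterion} in $\mathbb H^3/\pi$,
for suitable $h_0,\dots,h_4$.
\end{proposition}

\begin{proof}
The set $\Lambda(\pi)$ is perfect. So we can choose ten small closed discs $O_i^\pm$,
$0\le i\le4$, in $\Omega_+\cup\Omega_-$, centred on $\Lambda(\pi)$, such that all their
$H$-translates are pairwise disjoint. We take $O_0^+\subset\Omega_+$ and $O_0^-\subset\Omega_-$.
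Choose $h_i$ for the pair $O_i^\pm$ by lemma \ref{primitive}, with distinct translation lengths.
This gives the second condition.

Let $O$ be the union of the ten discs. The $h_i$ freely generate a Schottky group, whose
nontrivial elements map the complement of $O$ into $O$. The nontrivial elements of $H$ map $O$
into its complement. The ping-pong lemma gives the first condition.

The lift of $\Sigma$ to $\mathbb H^3$ extends to a map of a closed disc, with boundary
$\Lambda(H)$. Its intersection number with a geodesic ending in $\Omega_+\cup\Omega_-$ is $\pm1$ if
$\Lambda(H)$ separates the endpoints, and $0$ otherwise. The intersection number in the third
condition is the sum of these numbers for the geodesics $k\cdot\operatorname{axis}(h_0)$, where
$k$ runs through the double cosets $H\backslash K/\langle h_0\rangle$.

The trivial double coset contributes $\pm1$. Any other is represented by a reduced word which
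begins with a letter $h_i^{\pm1}$ and does not end with $h_0^{\pm1}$. Such a word maps both fixed
points of $h_0$ into the single disc $O_i^\pm$, so it contributes $0$.
\end{proof}

\subsection{Non-existence of universal invariants}

A \emph{compression body} is a connected manifold obtained from balls and cylinders
$\Sigma_i\times[0,1]$ over closed surfaces by attaching 1-handles away from the
$\Sigma_i\times\{0\}$. A \emph{twisted $I$-bundle} is the orientable $I$-bundle over a closed
non-orientable surface.

\begin{theorem}\label{MT}
Let $M$ be a connected oriented 3-manifold of one of the following two kinds.
\begin{enumerate}
\item The interior of $M$ has a complete hyperbolic metric of finite volume.
\item $M$ is compact, its interior has a convex cocompact hyperbolic metric, and $M$ is neither a
compression body nor a twisted $I$-bundle.
\end{enumerate}
Then in infinitely many degrees $M$ has weight systems which vanish on diagrams with an isolated
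chord and are not integrable. In particular there is no universal Vassiliev invariant for links in
$M$, framed or unframed.
\end{theorem}

\begin{proof}
Write the interior of $M$ as $\mathbb H^3/\pi$. It is enough to find one subgroup $H$ as in
proposition \ref{pingpong}. Its subgroups of finite index have the same limit set and unbounded
genus, so theorem \ref{criterion} then gives infinitely many degrees.

Every hyperbolic 3-manifold of finite volume contains a closed immersed quasi-Fuchsian surface.
This is due to Kahn and Markovic \cite{KM} in the closed case, and to Masters and Zhang \cite{MZ}
in the cusped case; see also \cite{BC}. Here $\Lambda(\pi)$ is the whole sphere, so we are done.

Now let $M$ be of the second kind, with nonempty boundary. By a theorem of Thurston, every finitely
generated subgroup of $\pi$ is convex cocompact \cite[proposition 7.1]{Mor}. So every closed
oriented surface subgroup $H$ is quasi-Fuchsian. If $\Lambda(\pi)$ misses $\Omega_+$ or $\Omega_-$, that
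disc is a component of the domain of discontinuity of $\pi$. In that case $H$ is conjugate into the
group of an incompressible component of $\partial M$. We must therefore find a surface subgroup for
which this does not happen.

Cut $M$ along compressing discs into balls and pieces $M_i$ with incompressible boundary. The groups
$\pi_1(M_i)$ are free factors of $\pi$. The incompressible components of $\partial M$ are those
components of the $\partial M_i$ which carry no trace of the discs. There are three cases.

Suppose first that some $M_i$ is not an $I$-bundle. Cooper, Long and Reid \cite[theorem 1.1]{CLR} prove
that a compact hyperbolizable 3-manifold with nonempty incompressible boundary is either covered by a
product or contains a closed orientable $\pi_1$-injective surface whose group is not conjugate into a
boundary group. The first alternative would make $M_i$ an $I$-bundle \cite[chapter 10]{Hem}, so the
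second holds. Conjugates of the free factors intersect trivially unless they coincide, and each factor
is its own normalizer. Hence this surface subgroup has the required property in $M$.

Suppose next that some $M_i$ is an $I$-bundle, all of whose boundary components carry a trace of the
discs. Let $H$ be the group of one of these components. The incompressible components of $\partial M$
belong to other free factors, so $H$ has the required property.

In the remaining case every $M_i$ is an $I$-bundle with an untouched boundary component. Then $M$ is a
twisted $I$-bundle or a compression body, which we have excluded.
\end{proof}

\begin{remark}\label{cylinder}
Handlebodies do have universal Vassiliev invariants \cite{AMR2}. Among convex cocompact manifolds,
theorem \ref{MT} therefore leaves undecided only the twisted $I$-bundles and the compression bodies
which are not handlebodies. Our method does not reach them, because all their closed
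$\pi_1$-injective surfaces can be pushed to the boundary, where they meet no knot.

These exceptions include the cylinders of \cite{AM}, whose result we neither use nor contradict. We
could not, however, confirm the cancellation of boundary faces in \cite[section 4.3]{AM}. Moving a
trivalent vertex from the top of the cylinder to the bottom changes the signs of three propagators and
also reverses the boundary orientation, so the two contributions appear to add.
\end{remark}

\end{document}
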